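# Decremental Directed Minimum Cut: Exact Thresholds in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $k$-edge-connectivity of a directed graph can be tested under edge deletions in almost-linear total time, however large $k$ is. Given a directed graph with $m$ edges and polynomially bounded integer capacities, our Las Vegas algorithm detects the first deletion that brings the global minimum cut below $k$ and returns a cut of capacity less than $k$. Its total update time is $m^{1+o(1)}$, even against an adaptive adversary.

For general $k$, such a bound was known only for a fixed pair of vertices or for a static graph.

## 1 Introduction

A basic task in a network that loses edges is to notice when it stops meeting a connectivity requirement. We study this task for directed graphs, as the *decremental thresholded global minimum-cut* problem.

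Let $G=(V,E)$ be a directed graph with $n$ vertices, $m\ge n$ edges, and positive integer capacities bounded by a polynomial in $m$. Its *global minimum cut* is the least capacity entering a nonempty proper subset of $V$. Given a threshold $k$, we must say after every edge deletion whether this value is still at least $k$.

In the static setting, the classical bounds are $\tilde O(mn)$ [HO94] and, for unit capacities, $O(km\log n)$ [Gab95]. Quanrud [Qua25] and Mosenzon [Mos25] obtained $(1+\epsilon)$-approximations in $m^{1+o(1)}/\epsilon$ time, which still costs a factor $k$ for an exact answer. Fleischmann, Li, Saranurak and Wang [FLSW26] recently removed this factor and solved the exact problem in $m^{1+o(1)}$ time.

Dynamic bounds have not kept up. Under deletions, the case $k=1$ has near-linear total time [BPW19], and the published bounds for $k=2$ are superlinear [GHI+17, GGI25]. Under insertions, Saranurak, Xie and Zhou [SXZ26] extended Gabow's algorithm and obtained $O(km\log n)$ total time for unit capacities.

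For a fixed pair of vertices, any threshold can be tested in $m^{1+o(1)}$ total time under insertions [CKL+24] or deletions [BCK+24]. As [SXZ26] point out, those algorithms rely on a linear program of size $O(m)$, and none is known for the global problem. Running the decremental one on $2(n-1)$ pairs takes $nm^{1+o(1)}$ time. We remove the factor $n$.

**Theorem 1.1.** *There is a Las Vegas algorithm that, given a threshold $k$ and a directed graph with $m$ edges and polynomially bounded integer capacities undergoing edge deletions, reports initially and after each deletion whether the global minimum cut is at least $k$. At the first negative answer, it returns a cut of capacity less than $k$. The total update time is $m^{1+o(1)}$, in expectation and with high probability, against an adaptive adversary.*

The bound is optimal up to the factor $m^{o(1)}$. Restarting with smaller thresholds lets us maintain a cut.

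**Corollary 1.2.** *In the same setting, one can explicitly maintain a global minimum cut, or certify that its value is at least $k$, in $km^{1+o(1)}$ total time. For $0<\epsilon\le1$, one can explicitly maintain a $(1+\epsilon)$-approximate global minimum cut in $m^{1+o(1)}/\epsilon$ total time.*

Some restriction such as a threshold is needed for an exact almost-linear bound. Adding edges of huge capacity from every vertex to $s$, and from $t$ to every vertex, makes the minimum $s$–$t$ cut the global one. Hence maintaining the exact value in sparse capacitated graphs needs $m^{2-o(1)}$ total time under SETH [Dah16].

Theorem 1.1 does not follow by combining the static and fixed-pair algorithms. The flow instances in [FLSW26] are built around sampled arborescences, which a single deletion can destroy. We use a different decomposition and prove that it needs only $m^{o(1)}$ rebuilds.

**Related techniques.** Treating tested vertices as sources goes back to Hao and Orlin [HO94]. Splitting terminals into groups and recursing on small sink sides is the approach of [Qua25, Mos25], and the proof of Lemma 4.10 is Quanrud's "shrink-wrapping". We choose sources by Clarkson's reweighting scheme [Cla95], and our use of random ranks follows Cohen [Coh97]. Section 4.4 combines the per-volume slack of expander pruning [SW19] with the dual method of [BCK+24], whose min-ratio cut data structure is our only dynamic black box. Li [Li26] and Li and Wice [LW26] use that data structure in a similar way to balance edge weights.

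## 2 Overview

Fix a root $a\in V$, and let $\rho(X)$ be the current capacity entering $X$. A nonempty set $X\subseteq V\setminus\{a\}$ is *violating* if $\rho(X)<k$.

**From global cuts to minimal violating sets.** It suffices to detect a violating set in $G$ or in its reverse. We look for an inclusion-minimal one, $L$. In a subproblem, we may assume that $L$ lies in a given set $A$ and contains one of a given set of *terminals*. Each recursive call greatly reduces either the volume of $A$ or the number of terminals.

**Closed sets split the problem.** Give a demand of $k$ to each terminal in a group. Call $Y$ *closed* if enlarging it cannot decrease its entering capacity minus its demand. By submodularity, $L$ never crosses a closed set, and $L\subseteq Y$ if $L$ contains a terminal of the group. We maintain a growing closed set with small entering capacity for each group, and we recurse on these sets.

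**Sources keep closed sets small.** A set with small entering capacity can still be huge. We therefore choose a few *sources* so that every large set avoiding them has large entering capacity. If $L$ contains a source, a subproblem with the sources as terminals finds it. Otherwise we may remove the sources from $A$, and the closed sets become small.

**Choosing sources that survive deletions.** This is the main difficulty. Uniform sampling fails, since in a star only the center is useful. Greedy choices can fail too, since deletions can disable them one after another.

We sample sources from weights. When a sample stops working, we compute a set $W$ of small weight that contains every vertex able to add much flow, and we double the weights on $W$. The final graph has a small good source set, which is also good for all earlier graphs. Each $W$ contains a noticeable share of it, so there can be only a few doublings. To compute $W$ without testing every vertex, we test only the vertices of a denser sample that still works.

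**Why the running time is almost linear.** We rebuild when the oversized subproblems occupy about a $1/Q$ fraction of the volume, for a parameter $Q$. This happens only $Q^{1+o(1)}$ times, so these subproblems have total volume only $Q^{o(1)}$ times that of their parent. All other subproblems shrink by a factor far larger than the number of rebuilds.

## 3 Preliminaries

Let $c(X,X')$ be the capacity of the edges from $X$ to $X'$. For a vector $b$ on the vertices, write $b(X)=\sum_{v\in X}b(v)$. The function $\rho$ is submodular, and so is $\rho+b$.

**Normalization.** We may assume that $k$ is a polynomially bounded positive integer and that there are no loops. Cap all capacities at $k$, and add an edge $(a,v)$ of capacity $k$ for every $v\neq a$. Then duplicate every edge and double $k$. We first delete the added edges, and we simulate each real deletion by deleting its two copies in turn.

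There is initially no violating set, each capacity is at most $k/2$, and we stop at the first violation. Hence, at all times,
$$\rho(X)\ge k/2\ge1\qquad\text{for every nonempty }X\subseteq V\setminus\{a\}.\tag{1}$$

Let $\deg(v)\ge1$ count the edges incident to $v$ in the initial normalized graph, and let $\operatorname{vol}(X)=\sum_{v\in X}\deg(v)$. From now on, $m$ is a sufficiently large power of two with $\operatorname{vol}(V)\le m=O(\operatorname{vol}(V))$.

Minimizing $\rho+b$ over $X_0\subseteq X\subseteq X_1$ is a minimum $s$–$t$ cut problem with $O(\operatorname{vol}(X_1\setminus X_0))$ edges. All our instances scale to polynomially bounded integers, so this takes $\operatorname{vol}(X_1\setminus X_0)\,m^{o(1)}$ time [BCK+23].

**Parameters.** Logarithms are binary unless written $\ln$. Let $\gamma$ be a power of two with $\gamma=\Theta(\log^2m)$, and put
$$\ell=\log(2m),\quad h=\lceil\log^{1/5}m\rceil,\quad Q=\gamma^{h^2},\quad K=128\gamma^hQ,\quad s=K^{h^2+h},\quad p=s^4.$$
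All of these, and $m^{1/h}$, are $m^{o(1)}$. Also $\gamma\ge128h\ell$. We write *w.h.p.* when the failure probability is below every inverse polynomial in $m$.

**Streams.** For a power of two $\nu\le m$, a *$\nu$-stream* is a sequence of operations on an initially empty set $A\subseteq V\setminus\{a\}$ with $\operatorname{vol}(A)\le\nu$ throughout. An operation is either the *arrival* of a vertex in $A$ or the deletion of an edge whose head is in $A$. There are at most $2\nu$ operations.

**Closed sets.** Given demands $b\ge0$ on $A$, put $f=\rho-b$. A set $Y\subseteq A$ is *closed* if $f(X)\ge f(Y)$ whenever $Y\subseteq X\subseteq A$.

**Lemma 3.1 (No Crossing).** *Let $Y$ be closed and let $L\subseteq A$ be a minimal violating set. If $L$ meets $Y$ or $b(L)\ge k$, then $L\subseteq Y$.*

*Proof.* Suppose $L\not\subseteq Y$. If $L\cap Y\neq\emptyset$, minimality gives $\rho(L\cap Y)\ge k>\rho(L)$. If $L\cap Y=\emptyset$, then $b(L)\ge k$ and $f(L)<0$. In both cases $f(L)<f(L\cap Y)$. Submodularity gives $f(Y\cup L)<f(Y)$, a contradiction. ∎

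**Essential vertices.** Let $F$ be submodular on the subsets of $A$, and let $\theta>0$. A vertex $v$ is *$\theta$-essential* for $F$ if $F(X)\ge\min F+\theta$ for every $X\not\ni v$. In that case, adding $\theta$ to the value of every set containing $v$ raises the minimum by $\theta$.

**Lemma 3.2.**

1. *If $v$ is not $\theta$-essential for $F$, then every $D\subseteq A$ has a subset $X\not\ni v$ with $F(X)<F(D)+\theta$.*
2. *If $v$ is $\theta$-essential for $F+b$ with $b\ge0$, then it is $\theta$-essential for $F$.*
3. *Suppose $D$ minimizes $F$ among its own subsets. If $X_1,\dots,X_r\subseteq D$ satisfy $F(X_i)\le F(D)+\theta$, then $F(D\cap X_1\cap\dots\cap X_r)\le F(D)+r\theta$.*

*Proof.* For part 1, take $X'\not\ni v$ with $F(X')<\min F+\theta$. Then
$$F(X'\cap D)\le F(X')+F(D)-F(X'\cup D)<F(D)+\theta.$$
The contrapositive of part 2 follows by applying part 1 to a minimizer $D$ of $F+b$. Part 3 follows by induction from $F(X\cap X_i)\le F(X)+F(X_i)-F(D)$ for $X\subseteq D$. ∎

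## 4 The Decremental Algorithm

This section proves Theorem 1.1. Section 4.1 states the guarantees of two subroutines, and Section 4.2 combines them recursively. Sections 4.3 and 4.4 implement them. Section 4.5 bounds the total time.

### 4.1 What the Subroutines Must Provide

**Lemma 4.1 (Sources).** *Let $\pi$ be a power of two with $s^2/\nu\le\pi\le1$. There is a randomized procedure $\mathrm{Sources}(\nu,\pi)$ that reads a $\nu$-stream and works in rounds. In each round it maintains a set $S\subseteq A$, deciding the membership of a vertex when the round starts or when the vertex arrives. The caller may end the round by presenting a* witness*: a set $Y\subseteq A\setminus S$ with*
$$\operatorname{vol}(Y)\ge\frac{\nu}{Q}\qquad\text{and}\qquad\rho(Y)\le\frac{k\pi}{2s}\operatorname{vol}(Y).$$
*Suppose the stream is fixed in advance, although the witnesses may depend on $S$. Then w.h.p. there are at most $K$ rounds, $|S|\le4\pi\nu$ throughout, and the total time is $\nu m^{o(1)}$.*

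**Lemma 4.2 (Closed Sets).** *Let $1/4\le\beta\le m^{O(1)}$. There is a deterministic procedure $\mathrm{Closed}(\nu,\beta)$ that reads a $\nu$-stream whose vertices arrive with demands $b(v)\in[0,k]$. It explicitly maintains a growing set $Y\subseteq A$. After each operation, $Y$ is closed and $f(Y)\le\beta$.*

*As long as $f(X)\ge-\beta$ for all $X\subseteq A$, the total time is $\nu m^{o(1)}$. Only the time bound depends on this condition.*

### 4.2 Recursive Framework

**Definition 4.3 (Monitor).** Let $\tau\le\nu$ be powers of two. A *$(\nu,\tau)$-monitor* reads a $\nu$-stream in which at most $\tau$ arriving vertices are marked as terminals. It may halt the whole algorithm by reporting a violating set. It must do so once some minimal violating set $L\subseteq A$ contains a terminal.

**Few terminals.** Suppose $\tau\le p$. For each terminal $t$, run $\mathrm{Closed}(\nu,1/4)$ with $b(t)=k-1/2$ and all other demands zero. While its set is empty, closedness and integrality give $\rho(X)\ge k$ for all $X\subseteq A$ containing $t$.

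If its set $Y$ becomes nonempty, then $f(Y)\le1/4$ and (1) imply that $Y$ is violating and contains $t$. If the procedure exceeds its time bound, then some $X$ has $f(X)<-1/4$, and this $X$ is violating and contains $t$. In either case, we report a minimum $a$–$t$ cut of $G$. Apart from this final computation, the monitor takes $\nu m^{o(1)}$ time.

**Many terminals.** Suppose $\tau>p$. The monitor runs one copy of $\mathrm{Sources}(\nu,\pi)$ with $\pi=\tau/(4s\nu)$. Everything else is rebuilt in each round.

> **Algorithm 1: one round of a $(\nu,\tau)$-monitor**
>
> Create $p$ empty groups, rank them by a uniformly random permutation, and set $A_1=\dots=A_p=\emptyset$. Let the current vertices of $A$ arrive as one batch. For this batch and for each later operation:
>
> 1. Update $S$. Assign new terminals outside $S$ to the groups cyclically.
> 2. For $g=1,\dots,p$, update a copy of $\mathrm{Closed}(\nu,k\tau/p)$ on $A\setminus S$, with demand $k$ on group $g$ and zero elsewhere. Call its set $Y_g$. When a vertex enters $Y_g$, add it to $A_g$ unless it already belongs to a set $Y_{g'}$ of smaller rank.
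> 3. Let $I=\{g:\operatorname{vol}(A_g)>\nu/s\}$. If $\sum_{g\in I}\operatorname{vol}(A_g)>\gamma\nu/Q$, end the round with the witness $\bigcup_{g\in I}Y_g$ and start the next round.
> 4. Otherwise, update the following child monitors, passing on any deletion before the arrivals.
>    - A $(\nu,\tau/s)$-monitor on $A$, with terminal set $S$.
>    - For each nonempty $A_g$, a $(\nu_g,\min\{\tau,\nu_g\})$-monitor on $A_g$, with *all* terminals lying in $A_g$. Here $\nu_g$ is the least power of two with $\nu_g\ge\operatorname{vol}(A_g)$. This child is rebuilt whenever $\nu_g$ changes.

Each group has total demand at most $k\tau/p$. Thus the time bound of Lemma 4.2 applies, and
$$\rho(Y_g)\le2k\tau/p.\tag{2}$$

**Lemma 4.4 (Correctness).** *After Step 4, every minimal violating set $L\subseteq A$ that contains a terminal lies in the vertex set of some child and contains one of that child's terminals.*

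*Proof.* If $L$ meets $S$, take the first child. Otherwise $L\subseteq A\setminus S$ contains a terminal of some group, so by Lemma 3.1 it lies in that group's closed set. Let $g$ have the smallest rank among the groups whose closed sets meet $L$. Lemma 3.1 gives $L\subseteq Y_g$. The closed sets only grow, so no vertex of $L$ has ever been in one of smaller rank. Hence $L\subseteq A_g$. ∎

**Lemma 4.5 (Small Overlap).** *For a fixed stream, w.h.p. each vertex joins at most $\gamma$ sets $A_g$ during a round. When this holds, the set presented in Step 3 is a witness.*

*Proof.* Fix the source choices of the round. The order in which a vertex $v$ would enter the sets $Y_g$ over the remaining stream is then independent of the ranks. It joins $A_g$ exactly when the rank of $g$ is a new minimum in this order. These events are independent, with probabilities $1,1/2,1/3,\dots$. By a Chernoff bound, more than $\gamma$ of them occur with probability at most $2^{-\gamma}$.

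For $Y=\bigcup_{g\in I}Y_g$ in Step 3, it follows that $\operatorname{vol}(Y)\ge\nu/Q$ and $\operatorname{vol}(Y)\ge|I|\nu/(s\gamma)$. By (2),
$$\rho(Y)\le\frac{2k\tau|I|}{p}\le\frac{8\gamma k\pi}{s^2}\operatorname{vol}(Y)\le\frac{k\pi}{2s}\operatorname{vol}(Y).\qquad∎$$

### 4.3 Choosing the Sources

We now prove Lemma 4.1. Each vertex has an integer weight $w(v)$, which equals $\deg(v)$ on arrival and changes only between rounds. We view it as $w(v)$ tokens placed on $v$. We assume for now that
$$w(A)\le2\nu,\tag{3}$$
and we verify this at the end of the subsection.

Choose powers of two $1=\pi_0\ge\pi_1\ge\dots\ge\pi_h=\pi$ with $\pi_{j-1}/\pi_j\le2m^{1/h}$. In each round and for each *level* $j$, sample every token independently with probability $\pi_j$. Let $R_j(v)$ count the sampled tokens on $v$. The sources are $S=\{v:R_h(v)>0\}$. Define
$$\theta_j=\frac{k}{K^{j^2}},\qquad\eta_j=\frac{\theta_j\pi_j}{K^j},\qquad\varepsilon_j=\frac{32\gamma^j}{K},$$
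$$F_j=\rho+\theta_jR_j-\eta_jw,\qquad\hat F_j=F_j-\eta_jw.$$
In flow terms, each sampled token supplies $\theta_j$ and each token demands $\eta_j$. The unmet demand is then $-\min F_j$.

Level $j$ *fails* if $F_j(X)<-\varepsilon_j\eta_j\nu$ for some $X\subseteq A$. Level $0$ never fails, since $F_0=\rho$. A witness $Y$ shows that level $h$ fails: we have $\eta_h=k\pi/s$ and $\varepsilon_h=1/(4Q)$, while $F_h(Y)\le-\eta_h\nu/(2Q)$.

> **Algorithm 2: ending a round**
>
> 1. Find the smallest failing level $j$ and a minimizer $D$ of $F_j$. Call a set $X\subseteq D$ *cheap* if $\hat F_j(X)<\hat F_j(D)+\theta_j$.
> 2. For each $v\in D$ with $R_{j-1}(v)>0$, find a cheap set avoiding $v$, if one exists.
> 3. Let $W$ be the intersection of $D$ with all the sets found. Double $w$ on $W$.

Since $D$ minimizes $F_j$,
$$\hat F_j(X)\ge\hat F_j(D)+\eta_jw(D\setminus X)\qquad\text{for all }X\subseteq D.\tag{4}$$
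In particular, Lemma 3.2(3) applies to cheap sets.

We first show that $W$ has small weight. Let $E_j$ be the set of $\theta_j$-essential vertices for $\hat F_j$.

**Lemma 4.6 (Sampling).** *W.h.p., throughout a round, $R_j(A)\le4\pi_j\nu$ for all $j$, and $R_{j-1}(E_j)\le16\pi_{j-1}\nu/K^j$ for all $j\ge1$.*

*Proof.* Condition on the history before the round. By a union bound, it suffices to consider one level and one moment of the remaining stream. The first claim follows from (3) and a Chernoff bound.

For the second, reveal the level-$j$ sample gradually. Let $R$ count the sampled tokens revealed so far. While some unrevealed token lies on a $\theta_j$-essential vertex for $\rho+\theta_jR-2\eta_jw$, reveal whether it is sampled.

Each success raises the minimum of this function by $\theta_j$, and that minimum lies in $[-4\eta_j\nu,0]$. So there are at most $4\pi_j\nu/K^j$ successes. By a Chernoff bound, the process reveals $8\nu/K^j$ or more tokens with probability at most $\exp(-\pi_j\nu/K^j)\le e^{-s}$.

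By Lemma 3.2(2), all tokens on $E_j$ have been revealed when the process stops. Thus $w(E_j)\le8\nu/K^j$ w.h.p. Since $R_{j-1}$ is independent of $E_j$, another Chernoff bound finishes the proof. ∎

We assume these bounds from now on.

**Lemma 4.7 (Small Weight).** *Before the doubling, $w(W)\le4\varepsilon_{j-1}\nu$.*

*Proof.* Step 2 finds at most $4\pi_{j-1}\nu$ cheap sets, and $\hat F_j(D)<0$. Lemma 3.2(3) therefore gives
$$\rho(W)\le2\eta_jw(W)+4\theta_j\pi_{j-1}\nu.$$
If $v\in W$ has $R_{j-1}(v)>0$, then no cheap set avoids $v$, so $v\in E_j$ by Lemma 3.2(1). Hence $R_{j-1}(W)\le16\pi_{j-1}\nu/K^j$. Since level $j-1$ does not fail,
$$w(W)\le\frac{\rho(W)+\theta_{j-1}R_{j-1}(W)}{\eta_{j-1}}+\varepsilon_{j-1}\nu\le\frac{w(W)}2+\frac{4\nu}{K^j}+\frac{16\nu}{K}+\varepsilon_{j-1}\nu.$$
The claim follows from $20/K\le\varepsilon_{j-1}$. ∎

To bound the number of rounds, we compare with a good source set for a later graph. The next lemma supplies one. It is proved in Appendix A.

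**Lemma 4.8 (Few Sources Suffice).** *Suppose $\rho(X)\ge\kappa>0$ for every nonempty $X\subseteq A$. For every $d\ge0$, there is $R:A\to\mathbb Z_{\ge0}$ such that $R(A)\le2d(A)/\kappa$ and $\rho(X)+\kappa R(X)\ge d(X)$ for all $X\subseteq A$.*

**Lemma 4.9 (Progress).** *Suppose (3) holds up to and including the doubling that ends round $t$. Then at most $16\ell/\varepsilon_j$ of the first $t$ rounds end at level $j$.*

*Proof.* Let $A^*,\rho^*,w^*$ be the state just after that doubling. By (1), Lemma 4.8 applies to this state with $\kappa=k/2$ and $d=2\eta_jw^*$. It gives $R^*$ with $R^*(A^*)\le N:=16\eta_j\nu/k$. At every earlier time we have $A\subseteq A^*$, $\rho\ge\rho^*$ and $w\le w^*$. Therefore
$$\hat F_j(X)\ge-\tfrac k2R^*(X)\qquad\text{for all }X\subseteq A.$$

Consider a round that ends at level $j$. For each $v\in D\setminus W$ with $R^*(v)>0$, one of the cheap sets found in Step 2 avoids $v$. Let $X$ be the intersection of $D$ with these at most $N$ sets. Then $R^*(X)\le R^*(W)$, and Lemma 3.2(3) gives
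$$-\tfrac k2R^*(W)\le\hat F_j(X)\le\hat F_j(D)+N\theta_j\le-\left(\varepsilon_j-\tfrac{16}{K}\right)\eta_j\nu\le-\tfrac12\varepsilon_j\eta_j\nu.$$
Thus $R^*(W)\ge\varepsilon_jN/16$. By (3), each vertex is doubled at most $\ell$ times. The sum of $R^*(W)$ over the first $t$ rounds is therefore at most $\ell N$. ∎

The following lemma is also proved in Appendix A.

**Lemma 4.10.** *Algorithm 2 can be implemented in $\nu m^{o(1)}$ time.*

*Proof of Lemma 4.1.* We show by induction on $t$ that the first $t$ doublings add at most $\nu/2$ weight in total. Suppose this holds for $t-1$. Then (3) holds during round $t$. By Lemma 4.7, the next doubling adds at most $4\varepsilon_h\nu\le\nu/2$, so (3) still holds after it. Lemmas 4.7 and 4.9 now bound the total added weight by
$$\sum_{j=1}^h\frac{16\ell}{\varepsilon_j}\cdot4\varepsilon_{j-1}\nu=\frac{64h\ell}{\gamma}\,\nu\le\frac\nu2.$$

Hence (3) always holds, and at most $\sum_{j\ge1}16\ell/\varepsilon_j\le\ell K/\gamma<K$ rounds end. In particular, we need Lemma 4.6 only for the first $K$ rounds. That lemma gives $|S|\le4\pi\nu$, and Lemma 4.10 gives the time bound. ∎

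### 4.4 Maintaining a Closed Set

We now prove Lemma 4.2. We give each vertex a little extra demand, which absorbs the error of an approximately optimal flow. Put
$$\mu=\frac{\beta}{2\nu},\qquad H=\frac{8\ell}{\mu},\qquad d(v)=b(v)+\mu\deg(v),\qquad\bar f=\rho-d,\qquad Z=A\setminus Y.$$

Every vertex has a *height* $y_v$. It is $0$ outside $A$, it is $4H$ on $Y$, and it varies on $Z$. There are three kinds of *links*, each with a capacity $c_e$ and a *tension* $z_e$.

1. Each current edge $(u,v)$ with $v\in A$ is a link, with its own capacity and tension $y_v-y_u$.
2. Each $v\in Z$ has a *drain* from $v$ to $a$, with capacity $M$ and tension $-y_v$.
3. Each $v\in Z$ has a *feed* from $a$ to $v$, with capacity $M$ and tension $y_v-3H$.

Here $M$ is a sufficiently large polynomial in $m$. The *energy* is
$$\Psi=\Psi_0-\sum_e\ln\!\left(1+\frac{c_e|z_e|}{2}\right),\qquad\text{where}\quad\Psi_0=\sum_ec_e\max\{z_e,0\}-\sum_{v\in A}d(v)y_v.$$
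If all heights on $Z$ lie in $[0,3H]$, then drains and feeds contribute nothing to $\Psi_0$, and
$$\Psi_0=\int_0^{4H}\bar f(\{v:y_v>t\})\,dt.\tag{5}$$

**Definition 4.11 (Equilibrium).** The heights are in *equilibrium* if $0<y_v<3H$ on $Z$ and there is a flow $0\le\phi\le c$ on the links, with net inflow $d(v)$ at each $v\in Z$, such that
$$\phi_e\le2/|z_e|\ \text{ if }z_e<0,\qquad c_e-\phi_e\le2/z_e\ \text{ if }z_e>0.\tag{6}$$

The flow is used only in the analysis. We write $\phi(X,X')$ for its total value on links of the first kind from $X$ to $X'$.

Appendix B proves the following lemma. It assumes that bounded energy keeps the heights polynomially bounded, which we verify below.

**Lemma 4.12 (Settling).** *There is a deterministic procedure $\mathrm{Settle}$ that changes heights on $Z$, never increases $\Psi$, and stops in equilibrium. It then either returns $v\in Z$ with $y_v>3H/2$ or certifies that $y_v\le5H/2$ on all of $Z$.*

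*A height query or an update to a link takes amortized time $m^{o(1)}$. All calls together take $(\nu+\Delta)m^{o(1)}$ time, where $\Delta$ is the total energy decrease during the calls.*

The next two lemmas handle the two outcomes.

**Lemma 4.13 (Low Heights Certify Closedness).** *In equilibrium, if $y_v\le5H/2$ on $Z$, then $Y$ is closed.*

*Proof.* Let $W\subseteq Z$ and $O=V\setminus(Y\cup W)$. By (6), each edge from $Y$ to $W$ carries at most $2/H$, each edge from $W$ to $Y$ is within $2/H$ of saturation, and each feed carries at most $4/H$. Flow conservation on $W$ gives
$$d(W)\le c(O,W)-c(W,Y)+6\operatorname{vol}(W)/H.$$
Hence
$$f(Y\cup W)-f(Y)=c(O,W)-c(W,Y)-b(W)\ge(\mu-6/H)\operatorname{vol}(W)\ge0.\qquad∎$$

**Lemma 4.14 (Growing from a High Vertex).** *In equilibrium, given $v\in Z$ with $y_v>3H/2$, we can find a set $W\subseteq Z$ containing $v$ such that*
$$\bar f(X\cup W)\le\bar f(X)+\mu\operatorname{vol}(W)\qquad\text{whenever }Y\subseteq X\subseteq A.\tag{7}$$
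*This takes $\operatorname{vol}(W)\,m^{o(1)}$ time.*

*Proof.* For $t\in[H/2,3H/2]$, let $W_t$ be the component of $v$ in the subgraph induced on $\{u\in Z:y_u>t\}$, ignoring directions. Let $r(t)$ be the sum of $2/|z_e|$ over links of the first kind with one endpoint in $W_t$ and the other outside $Y\cup W_t$.

The outer endpoint of such a link has height at most $t$. So the link contributes only for $t$ in an interval of length $|z_e|$, and
$$\int_{t_1}^{t_2}r(t)\,dt\le2\operatorname{vol}(W_{t_1}).$$
Split $[H/2,3H/2]$ into $\ell$ equal intervals. In one of them, $\operatorname{vol}(W_t)$ changes by a factor of at most two. That interval contains a value $t$ with
$$r(t)\le\frac{4\ell}{H}\operatorname{vol}(W_t)=\frac\mu2\operatorname{vol}(W_t).$$
Lower $t$ from $3H/2$, growing $W_t$ with a priority queue, until this inequality first holds. Return $W=W_t$. The search inspects only edges incident to $W$.

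To prove (7), put $W'=W\setminus X$ and $O=V\setminus(X\cup W)$. Each drain in $W$ carries at most $4/H$, so conservation gives
$$d(W')\ge\phi(O,W')-c(W',X)-\phi(W',O)-4|W|/H.$$
Therefore, by (6),
$$\begin{aligned}\bar f(X\cup W)-\bar f(X)&=c(O,W')-c(W',X)-d(W')\\&\le c(O,W')-\phi(O,W')+\phi(W',O)+4|W|/H\\&\le r(t)+4|W|/H\le\mu\operatorname{vol}(W).\qquad∎\end{aligned}$$

*Proof of Lemma 4.2.* An arriving vertex joins $Z$ at height $0$. After each operation, call $\mathrm{Settle}$. While it returns a vertex, move the set $W$ of Lemma 4.14 into $Y$ and call $\mathrm{Settle}$ again.

**Correctness.** When the loop stops, $Y$ is closed by Lemma 4.13. By (7) with $X=Y$, moving $W$ increases $f(Y)$ by at most $2\mu\operatorname{vol}(W)$. Arrivals and deletions do not increase $f(Y)$. Thus $f(Y)\le2\mu\nu=\beta$.

**Energy increases.** Initially $\Psi=0$. Each of the following events occurs in equilibrium.

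- An arrival adds links of tension at most zero and changes no existing tension. It does not increase $\Psi$.
- A deletion removes one link and increases $\Psi$ by $O(\log m)$.
- Moving $W$ into $Y$ replaces each level set $X$ in (5) by $X\cup W$. By (7), this increases $\Psi_0$ by at most $4H\mu\operatorname{vol}(W)=32\ell\operatorname{vol}(W)$. It also changes $O(\operatorname{vol}(W))$ logarithmic terms, each by $O(\log m)$.

The total increase is $O(\nu\log m)$.

**Runtime.** Let $\xi$ be the sum of the distances of the heights on $Z$ from $[0,3H]$. Drains and feeds contribute $M\xi$ to $\Psi_0$. For large enough $M$, clipping the heights to $[0,3H]$ changes the other terms of $\Psi_0$ by at most $M\xi/2$. By (5),
$$\Psi\ge4H\min_X\bar f(X)+M\xi/2-O(\nu\log(m+\xi)).$$
Since $\min\bar f\ge-d(A)$ and $\Psi\le O(\nu\log m)$, a large enough $M$ forces $\xi\le1$. So heights always remain polynomially bounded.

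If $f\ge-\beta$, then $\bar f\ge-3\beta/2$. As $H\beta=16\ell\nu$, we get $\Psi\ge-O(\nu\log m)$. The total energy decrease is then $O(\nu\log m)$, and Lemma 4.12 bounds the time for settling by $\nu m^{o(1)}$. The sets $W$ are disjoint, so finding and moving them takes the same time. ∎

### 4.5 Proof of the Main Theorem

*Proof of Theorem 1.1.* Run an $(m,m)$-monitor in which all vertices of $V\setminus\{a\}$ arrive as terminals. Do the same for the reverse graph. If a bound from Lemma 4.1 or Lemma 4.5 is exceeded, restart with fresh randomness and replay the deletions.

**Correctness.** Only monitors with few terminals report, and they report only violating sets. Conversely, suppose a violating set exists, and take a minimal one. Repeated use of Lemma 4.4 leads to a monitor with few terminals that must report.

**Adaptivity.** Every answer before termination is "at least $k$", regardless of our random choices. We may therefore regard the deletion sequence as fixed. The stream of a monitor is determined by this sequence and by the random choices of its proper ancestors. Hence Lemmas 4.1 and 4.5 apply to every monitor.

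**Runtime.** Suppose their bounds hold. Excluding its children, a $(\nu,\tau)$-monitor takes $\nu m^{o(1)}$ time, since it runs at most $Kp$ copies of $\mathrm{Closed}$ and one copy of $\mathrm{Sources}$.

Let $\delta=2/h$, and define the *size* of a $(\nu,\tau)$-monitor as $\nu(\nu\tau)^\delta$. Consider one round at its last execution of Step 4. The successive parameters $\nu_g$ used for a set $A_g$ sum to at most $4\operatorname{vol}(A_g)$. Relative to the parent, the children of this round have the following sizes.

- The child with terminal set $S$ has relative size $s^{-\delta}$.
- The sets $A_g$ with $g\notin I$ have volume at most $\nu/s$ each and $\gamma\nu$ in total. Their monitors have total relative size at most $4\gamma s^{-\delta}$.
- The sets $A_g$ with $g\in I$ have total volume at most $\gamma\nu/Q$. Their monitors have total relative size at most $4(\gamma/Q)^{1+\delta}$.

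Over at most $K$ rounds, the total relative size is at most
$$K(1+4\gamma)s^{-\delta}+4K(\gamma/Q)^{1+\delta}=\frac{1+4\gamma}{K^{2h+1}}+512\gamma^{1+\delta-h}\le\frac12.$$
So all monitors together have size at most $2m^{1+2\delta}=m^{1+o(1)}$, and the total time is $m^{1+o(1)}$. This also bounds the number of monitors created before any restart. By a union bound, w.h.p. no restart occurs. Independent restarts give the same bound in expectation. ∎

*Proof of Corollary 1.2.* Binary search with Theorem 1.1 finds the current minimum cut value $\lambda$ and a minimum cut in $m^{1+o(1)}$ time. Keep this cut, and run the theorem with fresh randomness and threshold $\min\{\lambda,k\}$. Recompute when it reports. This happens at most $k$ times.

For the approximation, use the threshold $\lceil\lambda/(1+\epsilon)\rceil$. The stored cut never gains capacity, so it remains a $(1+\epsilon)$-approximation until the next report. There are $O(\epsilon^{-1}\log m)$ reports. ∎

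## A Omitted Proofs

*Proof of Lemma 4.8.* Start with $R=0$. While some vertex $v$ is $\kappa$-essential for $\hat F=\rho+\kappa R-2d$, increase $R(v)$ by one. Each step raises $\min\hat F\in[-2d(A),0]$ by $\kappa$. So the process stops with $R(A)\le2d(A)/\kappa$.

The function $\rho'=\rho+\kappa R$ is the entering capacity in a graph with additional root edges. Suppose that a minimizer $D$ of $\rho'-d$ has negative value. Then $d(D)>\rho'(D)\ge\kappa$, and so
$$\hat F(D)<-d(D)<-\kappa.\tag{8}$$
As in (4), $D$ minimizes $\hat F$ among its own subsets.

**A minimal family.** No vertex is essential. By Lemma 3.2(1), each $v\in D$ is avoided by some $X\subseteq D$ with $\hat F(X)<\hat F(D)+\kappa$. These sets are nonempty by (8). Choose a minimal subfamily $X_1,\dots,X_r$ with empty intersection. Then $r\ge2$.

For $v\in V$, let $I_v=\{i:v\in X_i\}$, so that $|I_v|\le r-1$. Define
$$Z_t=\{v:|I_v|\ge t\}\quad(1\le t\le r-2),\qquad P_i=\{v:I_v=[r]\setminus\{i\}\}\quad(1\le i\le r).$$
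The sets $P_i$ are disjoint subsets of $D$. They are nonempty by the minimality of the family.

**Uncrossing.** Each vertex $v$ lies in exactly $|I_v|$ of the new sets. An edge $(u,v)$ enters $|I_v\setminus I_u|$ of the sets $X_i$, and it enters at most that many new sets:

- If $|I_u|\le r-2$, it enters $\max\{|I_v|-|I_u|,0\}$ of them.
- If $|I_u|=r-1$, it enters at most one, and only when $|I_v|=r-1$ and $I_v\ne I_u$.

Consequently,
$$\sum_i\hat F(X_i)\ge\sum_t\hat F(Z_t)+\sum_i\hat F(P_i)\ge(r-2)\hat F(D)+r\kappa-2d(D).$$
By (8), the right side exceeds $r(\hat F(D)+\kappa)$. This contradicts the choice of the $X_i$. Hence $\rho'\ge d$ on all subsets of $A$. ∎

*Proof of Lemma 4.10.* Step 1 takes $h$ minimum-cut computations on $A$. For Step 2, let $P=\{v\in D:R_{j-1}(v)>0\}$. For $U\subseteq P$, define
$$\Phi_U(X)=\hat F_j(X)+\theta_j|U\cap X|\qquad(X\subseteq D).$$
A minimizer $X_U$ has $\hat F_j(X_U)\le\hat F_j(D)+\theta_j|U|$. By (4),
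$$\operatorname{vol}(D\setminus X_U)\le w(D\setminus X_U)\le K^j|U|/\pi_j.\tag{9}$$

If $U'\subseteq U$, then $\Phi_{U'}$ has a minimizer containing $X_U$. Indeed, for any $X\subseteq D$,
$$\Phi_{U'}(X\cup X_U)-\Phi_{U'}(X)\le\Phi_{U'}(X_U)-\Phi_{U'}(X\cap X_U)\le\Phi_U(X_U)-\Phi_U(X\cap X_U)\le0.$$

Compute $X_P$, and split $P$ recursively into halves. For each half $U'$ of a set $U$, minimize $\Phi_{U'}$ over $X_U\subseteq X\subseteq D$. Store each minimizer by its complement in $D$. By (9), the instances at one depth have total volume at most
$$2K^j|P|/\pi_j\le16K^hm^{1/h}\nu=\nu m^{o(1)}.$$
There are $O(\log m)$ depths.

For $U=\{v\}$, every set containing $v$ has $\Phi_U$-value at least $\hat F_j(D)+\theta_j$. So a cheap set avoiding $v$ exists exactly when $\min\Phi_U<\hat F_j(D)+\theta_j$, and then $X_U$ is one. This test needs only the edges incident to $D\setminus X_U$. Finally, $W$ is obtained by removing the complements of these cheap sets from $D$. ∎

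## B Data Structure for Reaching Equilibrium

We use the following result.

**Theorem B.1 (Min-Ratio Cuts [BCK+24, Definition 5.2 and Theorem 5.4]).** *Consider an undirected graph of size $N$ with edge weights $u\in[1/U,U]$, where $\log U\le\operatorname{polylog}N$. It has vertex potentials and a vertex gradient $g$, whose entries lie in $[-U,U]$ and sum to zero. Fix $\epsilon>0$. For some $\alpha=N^{o(1)}$, a deterministic data structure supports the following in amortized time $N^{o(1)}$ per operation and per returned edge.*

- *Insert or delete an edge, transfer gradient between two vertices, or query a potential.*
- *Report numbers $\bar g\le0$ and $\bar u>0$ such that, for an implicit set $C$,*
$$g(C)=\bar g,\qquad u(\partial C)\le\bar u,\qquad\frac{\bar g}{\bar u}\le\frac1\alpha\min_{C'}\frac{g(C')}{u(\partial C')}.$$
- *Toggle $C$: add a given $\sigma\in(0,1/\bar u]$ to its potentials. This returns a set containing every edge $e$ whose potential difference has changed by at least $\epsilon/u_e$ since it was inserted or last returned.*

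*The first $t$ toggles return at most $tN^{o(1)}/\epsilon$ edges in total.*

*Proof of Lemma 4.12.* A link contributes $\psi(z)=c\max\{z,0\}-\ln(1+c|z|/2)$ to the energy. Put
$$u(z)=\frac1{2/c+|z|}\le\frac c2,\qquad x(z)=\psi'(z)=\begin{cases}u(z)&z\le0,\\c-u(z)&z\ge0.\end{cases}$$
Then $x'=u^2$, and $1/u$ is $1$-Lipschitz.

**Stored values.** Apply Theorem B.1 with $\epsilon=1/(64\alpha)$ to the links incident to $Z$, merging all vertices outside $Z$ into $a$. Each link stores a past tension $\tilde z_e$. Let $\tilde x_e=x(\tilde z_e)$, and give the link weight $\tilde u_e=u(\tilde z_e)$. The gradient at $v\in Z$ is the net inflow of $\tilde x$ minus $d(v)$. The gradient at $a$ makes the sum zero.

Heights are potentials relative to $a$, with an offset fixed on arrival. Whenever a link is returned, we refresh its stored tension, its weight and the gradient. Thus $\tilde u_e|z_e-\tilde z_e|\le\epsilon$ between toggles.

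We allocate $\nu+2^{\lceil\sqrt{\log m}\rceil}$ nodes in advance, so that $\log U=O(\log m)$ is polylogarithmic in $N$. An unused node is a leaf attached to $a$ with gradient zero, and it affects no flow.

**Descent.** While $\bar g/\bar u\le-1/(4\alpha)$, toggle with $\sigma=\epsilon/\bar u$. The tension changes satisfy $\sum_e\tilde u_e|\Delta z_e|\le\epsilon$. Along the step we therefore have $\tilde u_e|z_e-\tilde z_e|\le2\epsilon$, which implies
$$u(z_e)\le2\tilde u_e\qquad\text{and}\qquad|x(z_e)-\tilde x_e|\le8\epsilon\tilde u_e.$$
The energy changes by at most
$$\sigma\bar g+8\epsilon\sum_e\tilde u_e|\Delta z_e|\le-\frac{\epsilon}{4\alpha}+8\epsilon^2=-\frac{\epsilon}{8\alpha}.$$
Hence there are $O(\alpha^2\Delta)$ toggles in total, and Theorem B.1 gives the time bound.

**Equilibrium.** When the loop stops, every set $C'$ has $|g(C')|\le\tilde u(\partial C')/4$. By the max-flow min-cut theorem, changing each $\tilde x_e$ by at most $\tilde u_e/4$ gives a flow $\phi$ with net inflow $d(v)$ at every $v\in Z$. On links not incident to $Z$, set $\phi_e=x(z_e)$. On the other links,
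$$|\phi_e-x(z_e)|\le\left(\tfrac14+8\epsilon\right)\tilde u_e\le u(z_e)/2.$$
This implies $0\le\phi\le c$ and (6). It also gives $\phi_e\ge c_e/4$ whenever $z_e\ge0$.

If some $v\in Z$ had $y_v\le0$, its drain would carry at least $M/4$ and its feed at most $1/H$. If $y_v\ge3H$, the roles would be reversed. For large $M$, both cases contradict conservation at $v$. So the heights are in equilibrium.

**Finding a high vertex.** The drain of $v$ stores an estimate $\tilde y_v$ with $|y_v-\tilde y_v|\le\epsilon(2/M+|\tilde y_v|)$. Keep a list of the vertices with $\tilde y_v\ge2H$. Every listed vertex has height above $3H/2$, and every unlisted vertex has height at most $5H/2$.

As in [BCK+24], numbers are stored with polylogarithmically many bits. The weights and step sizes lie between inverse-polynomial and polynomial bounds, so the slack above absorbs the rounding errors. ∎
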